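\documentclass[11pt]{amsart}
\usepackage{amssymb, amsfonts, enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PrePer}{\operatorname{PrePer}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\begin{document}

\title[Sublinear Bounds on Preperiodic Points]{Sublinear Bounds on Preperiodic
Points of Quadratic Dynamical Systems}
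\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37P35, 37P30 (primary); 11G50, 14G05 (secondary)}

\begin{abstract}
Let $c$ be an element of a number field $K$ whose denominator has $s$ prime
factors. We prove that $x^2+c$ has $O(s^{1-\delta})$ preperiodic points in $K$,
where $\delta>0$ is absolute and the implied constant depends only on
$[K:\QQ]$. The best unconditional bound until now was Benedetto's
$O(s\log s)$. We also prove the bound $O(\log s)$ whenever the height of $c$
exceeds a constant multiple of $s\log s$, which is the least order of magnitude
this height can have. The first bound extends to points of small canonical
height. It therefore improves the known lower bounds for the canonical height
of a wandering point, and it effectively bounds the depth of a rational
pre-image.
\end{abstract}

\maketitle


\section{Introduction}

\subsection{Bounding the Number of Preperiodic Points}

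By Merel's theorem \cite{merel}, the number of rational torsion points on an
elliptic curve over a number field is bounded in terms of the degree of the
field. Torsion points are the points with finite orbit under multiplication by
$2$, and Morton and Silverman \cite{ms} predicted the same uniformity for
endomorphisms of projective space. The basic case concerns
\[
f_c(x):=x^2+c.
\]
Write $f_c^N$ for the $N$th iterate, and $\PrePer(f_c,K)$ for the set of
$x\in K$ with finite orbit.

\begin{conjecture*}[Morton--Silverman]
If $K$ is a number field and $c\in K$, then $\#\PrePer(f_c,K)$ is bounded in
terms of $[K:\QQ]$.
\end{conjecture*}

This is open even for $K=\QQ$. The corresponding statement for the iterated
pre-images of a given point was proved by Faber, Hutz, Ingram, Jones, Manes,
Tucker and Zieve \cite{fhijmtz}, apart from finitely many points for each
degree. Doyle and Poonen \cite{dp} reduced the conjecture to periodic points,
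and Ji and Xie \cite{jx} have treated pre-images in general one-parameter
families. Looper \cite{looperabc} deduced the conjecture over a fixed field
from a generalization of the $abc$ conjecture. Zhang \cite{zhang} recently
proved its analogue for $x^d+c$ over a fixed field when $d\ge4$, and in many
cases when $d=3$. For $d\ge 4$ he uses Fermat curves of degree $d-1$, which
give no information when $d=2$.

The known unconditional bounds for arbitrary $f_c$ depend on the primes of bad
reduction. The \textbf{denominator} of $c$ is the least positive integer $b$
for which $bc$ is an algebraic integer. Throughout, we put
\[
s=s(c):=\max(2,\text{ the number of primes dividing the denominator of $c$}).
\]
Call and Goldstine \cite{cg} gave a bound exponential in $s$ when $K=\QQ$.
It was superseded by the following case of a theorem of Benedetto
\cite[Thm.~7.1]{benedetto}.

\begin{thm}[Benedetto]
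If $[K:\QQ]\le D$ and $c\in K$, then $\#\PrePer(f_c,K)=O_D(s\log s)$.
\end{thm}

Yap \cite{yap} extended this to all rational maps and to points of small
height, with a bound of the same order. As far as we know, the order $s\log s$
has not been lowered for quadratic polynomials; see the account in
\cite[\S1]{zhang}. We lower it by a power of $s$. Let $h$ be the absolute
logarithmic height, and $\hat h_c$ the canonical height of $f_c$.

\begin{thm}\label{main}
There is an absolute constant $0<\delta<1/2$ with the following property. For
each $D$ there is a constant $C=C(D)$ such that, if $[K:\QQ]\le D$ and
$c\in K$, then
\[
\#\left\{x\in K:\hat h_c(x)\le C^{-1}2^{-\sqrt s}\max(1,h(c))\right\}
\le C s^{1-\delta}.
\]
In particular, $\#\PrePer(f_c,K)\le Cs^{1-\delta}$.
\end{thm}

A product of $s$ distinct primes is at least $s!$, so $\max(1,h(c))$ is always
bounded below by a positive multiple of $s\log s$. If the height exceeds this
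minimum by a large enough constant factor, the improvement is exponential.

\begin{thm}\label{logthm}
For each $D$ there is a constant $C=C(D)$ such that, if $[K:\QQ]\le D$ and
$c\in K$ satisfies $h(c)\ge Cs\log s$, then
\[
\#\PrePer(f_c,K)\le C\log s.
\]
\end{thm}

Thus, if $c\in\QQ$ and $f_c$ has a rational cycle of length $n$, then the
denominator of $c$ has $\gg n^{1+\delta}$ prime factors. It has exponentially
many, unless both the numerator and the denominator of $c$ are at most $s^{Cs}$
in absolute value. These theorems do not prove the Morton--Silverman
conjecture. All their constants are effective, but our $\delta$ is very small.

Silverman \cite[Conj.~4.98]{ads} has also conjectured that
$\hat h_c(x)\ge\varepsilon(K)\max(1,h(c))$ for every non-preperiodic $x\in K$.
Versions in which $\varepsilon$ depends on $s$ are due to Ingram \cite{ingram},
Looper \cite{looper} and Yap \cite{yap}; Yap's count gives
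$\varepsilon=\exp(-O(s\log s))$. As observed in \cite{fhijmtz}, such
inequalities yield effective statements about pre-images. We obtain the
following.

\begin{cor}\label{lang}
For each $D$ there is a constant $C=C(D)$ such that the following hold whenever
$[K:\QQ]\le D$ and $a,c,x\in K$.
\begin{enumerate}[\textup(a\textup)]
\item If $x$ is not preperiodic for $f_c$, then
$\hat h_c(x)\ge 2^{-Cs^{1-\delta}}\max(1,h(c))$.
\item If $N\ge0$ is the least integer with $f_c^N(x)=a$, then
$N\le Cs^{1-\delta}+\log_2(1+h(a))$.
\end{enumerate}
\end{cor}


\subsection{Notation, Formal Branches, and the Proof Strategy}

Choose $\tau$ with $c=\tau/2-\tau^2/4$. The substitution $x=\tau/2-z$
conjugates $f_c$ to
\[
g(z):=z(\tau-z).
\]
If $t=1/\tau$, then the numbers $Y_j=g^j(z)/\tau$ satisfy
\begin{equation}\label{rec}
Y_j(1-Y_j)=tY_{j+1}\qquad(j\ge0).
\end{equation}
Until \S\ref{arith} we regard $t$ as an indeterminate. A \textbf{word} is a
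sequence $\epsilon=(\epsilon_0,\epsilon_1,\dots)$ of zeros and ones, infinite
unless we give its length. For each word, \eqref{rec} has a unique solution
$Y_j^\epsilon\in\ZZ[[t]]$ with constant terms $\epsilon_j$
(Lemma~\ref{series}). We write $\ord$ for the order of vanishing at $t=0$, and
$F'$ for $dF/dt$.

\begin{define}
Fix a finite nonempty set $X$ and an integer $E\ge1$. A \textbf{branch} is a
map $\sigma$ that assigns a word $\sigma(x)$ to each $x\in X$. Its
\textbf{center} is the point $(\sigma(x)_j)_{x\in X,\,0\le j<E}$. A
\textbf{system} is a finite nonempty set $\Sigma$ of branches with distinct
centers.

Given a system, put $R:=\QQ[[t]]^\Sigma$. Substituting $Y_j^{\sigma(x)}$ for
$Y_{x,j}$ in the $\sigma$-component defines a homomorphism
\[
\QQ[\,t,\ Y_{x,j}:x\in X,\ 0\le j<E\,]\longrightarrow R.
\]
Let $V_k$ be the image of the polynomials of total degree at most $k$. We call
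$\Sigma$ \textbf{$(k,m)$-independent} if $V_k+t^mR=R$.
\end{define}

So independence says that a polynomial of degree $k$ can have arbitrary
expansions modulo $t^m$ along all the branches at once. Multiplying by powers
of $t$ shows that an $(r,1)$-independent system is $(r+j,j+1)$-independent for
all $j\ge0$. For subspaces $U,V$ of a commutative algebra, $UV$ denotes the
span of the products, and $V^0$ denotes the span of $1$.

Our strategy is a form of Runge's method, which Levin \cite{levin} has applied
to pre-image problems. Let $X$ be a set of $n$ rational preperiodic points. At
each prime where $\tau$ has a pole, the coordinates of these points lie on a
branch, and so we obtain a system of $O(s)$ branches. If it is
$(k,m)$-independent, with $m/k$ large, then an interpolation determinant
\cite{laurent} shows that a typical bad prime contributes at most about
$\frac12\log s+2m$ to the height of $\tau$. In \S\ref{jets} we show that
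independence holds with $k,m=O(\log s)$ unless some branch is algebraic of small
degree, in which case $n=O(\log s)$. This gives Theorem~\ref{logthm}.

For Theorem~\ref{main} we use the fact that a typical bad prime contributes at
least about $\log s$. We therefore reach a contradiction if we can take $m$ to
be a \emph{small} multiple of $\log s$. When $n\ge s^{1-\delta}$, the product
formula makes the centers nearly orthogonal. In \S\ref{interp} we deduce from
this that they can be separated in degree $r=O(\delta\log s)$. The main step is
Theorem~\ref{jetthm}, which passes from $(r,1)$-independence to
$(k,50k)$-independence with $k=O(r)$. The arithmetic arguments are in
\S\ref{arith}.


\section{Branches and Interpolation}\label{interp}

In this section we construct the series $Y_j^\epsilon$ and give a criterion for
$(r,1)$-independence.

\begin{lem}\label{series}
For each word $\epsilon$, the equations \eqref{rec} have a unique solution
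$Y_j^\epsilon\in\ZZ[[t]]$ with $Y_j^\epsilon(0)=\epsilon_j$. These series have
the following properties.
\begin{enumerate}[\textup(a\textup)]
\item In a product of at most $k$ factors, each equal to $t$ or to one of these
series, the coefficient of $t^i$ has absolute value at most $6^i(4/3)^k$.
\item If $\epsilon$ and $\eta$ first differ at the index $l$, then
$\ord(Y_j^\epsilon-Y_j^\eta)=l-j$ for $j\le l$.
\item Let $t_0,y_0,\dots,y_l$ lie in the valuation ring of a complete
nonarchimedean field, with $|t_0|<1$. Suppose that $y_j(1-y_j)=t_0y_{j+1}$ and
$|y_j-\epsilon_j|<1$ for $j<l$. Then
$|y_j-Y_j^\epsilon(t_0)|\le|t_0|^{l-j}$ for $j\le l$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $U_j=Y_j$ if $\epsilon_j=0$, and $U_j=1-Y_j$ otherwise. The equations
become $U_j=U_j^2+tY_{j+1}$ with $U_j\in t\ZZ[[t]]$. The right side is a
$t$-adic contraction, so iteration from $U=0$ converges to the unique solution.
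For the submultiplicative norm $\|\sum a_it^i\|=\sum|a_i|6^{-i}$, the iteration
preserves the bounds $\|U_j\|\le1/3$, because
$\frac19+\frac16\cdot\frac43=\frac13$. This proves (a). Any two solutions of
\eqref{rec} satisfy
\begin{equation}\label{diff}
(\tilde Y_j-Y_j)(1-Y_j-\tilde Y_j)=t(\tilde Y_{j+1}-Y_{j+1}).
\end{equation}
In (b) and (c) the second factor on the left is a unit for $j<l$, so both
assertions follow by descending induction on $j$.
\end{proof}

A \textbf{face} of codimension $e$ in a cube $\{0,1\}^N$ is a subset defined by
fixing $e$ coordinates. Its indicator function is a polynomial of degree $e$.
The next lemma is a variant of the partial identification argument of Wigderson
and Yehudayoff \cite{wy}.

\begin{lem}\label{face}
Let $T$ be a nonempty set of at most $2^e$ vertices of a cube, and let
$\phi\colon T\to\RR$. Some face $Q$ of codimension at most $e$ satisfies
\[
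\Bigl|\sum_{p\in T\cap Q}\phi(p)\Bigr|\ge2^{-(e+1)^2}\max|\phi|.
\]
\end{lem}

\begin{proof}
We use induction on $e$, the case $e=0$ being clear. We may assume that
$\max|\phi|=|\phi(p)|=1$. If $|\sum_T\phi|\ge1/2$, take the whole cube.
Otherwise some $p_1\ne p$ has $|\phi(p_1)|\ge2^{-e-1}$. Split $T$ by a
coordinate at which $p$ and $p_1$ differ. One part has at most $2^{e-1}$
elements, and it contains $p$ or $p_1$. Apply the inductive hypothesis to that
part, and use $e^2+e+1\le(e+1)^2$.
\end{proof}

Define the \textbf{correlation} of two branches by
\[
\Gamma(\sigma,\eta):=\frac1{\#X}\sum_{x\in X}(-1)^{\sigma(x)_0+\eta(x)_0}.
\]

\begin{prop}\label{gram}
Let $\rho$ be a positive integer. If
$\sum_{\eta\in\Sigma}\Gamma(\sigma,\eta)^2\le2^\rho$ for every
$\sigma\in\Sigma$, then $\Sigma$ is $(23\rho,1)$-independent.
\end{prop}

\begin{proof}
Identify branches with their centers. If the conclusion fails, some nonzero
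$\omega\in\RR^\Sigma$ is orthogonal to all polynomials of degree at most
$23\rho$. Scale so that $\max|\omega|=|\omega(\sigma)|=1$, and put
\[
\phi(\eta):=\omega(\eta)\Gamma(\sigma,\eta)^{20\rho},\qquad
T:=\{\eta\in\Sigma:|\Gamma(\sigma,\eta)|>2^{-\rho}\}.
\]
Then $\sigma\in T$ and $\#T\le2^{3\rho}$. Lemma~\ref{face} gives a face $Q$ of
codimension at most $3\rho$ with $|\sum_{T\cap Q}\phi|\ge2^{-16\rho^2}$. On the
other hand,
\[
\sum_{\eta\notin T}|\phi(\eta)|\le2^{-\rho(20\rho-2)}2^\rho\le2^{-17\rho^2}.
\]
Hence $\sum_{\Sigma\cap Q}\phi\ne0$. Since $\Gamma(\sigma,\cdot)$ is a
polynomial of degree one, this contradicts the choice of $\omega$.
\end{proof}


\section{Algebraicity and Independence}\label{jets}

We now prove two criteria for $(k,m)$-independence with $m>k$. The first
applies to branches that come from a finite invariant set, and requires $k$ to
be about $2\log_2\#\Sigma$.

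\begin{lem}\label{cube}
Let $M=\bigoplus_{i\ge0}M_i$ be a graded vector space with commuting operators
$T_x$ of degree one, such that $T_x^2=0$ and $M_{i+1}=\sum_xT_xM_i$. If
$M_i\ne0$, then $\dim M\ge2^i$.
\end{lem}

\begin{proof}
We have $T_{x_1}\cdots T_{x_i}v\ne0$ for some $v\in M_0$ and distinct
$x_1,\dots,x_i$. The $2^i$ subproducts, applied to $v$, are linearly
independent. Indeed, given a relation, choose a minimal subset occurring in it
and apply the complementary product.
\end{proof}

The next proof constructs a curve from multiplication matrices, in the spirit
of Mourrain's commutation criterion \cite{mourrain}.

\begin{prop}\label{alg}
Let $E=1$ and let $\varphi\colon X\to X$ be a map. Suppose that
$\sigma(\varphi(x))_j=\sigma(x)_{j+1}$ for all $\sigma\in\Sigma$, $x\in X$ and
$j\ge0$. Fix $m\ge1$, and put $N=m\,\#\Sigma$ and $e=\lfloor\log_2N\rfloor$. If
$\Sigma$ is not $(2e+1,m)$-independent, then for some $\sigma\in\Sigma$ the
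series $Y_0^{\sigma(x)}$, $x\in X$, generate an extension of $\QQ(t)$ of degree
at most $N$.
\end{prop}

\begin{proof}
Write $Y_x=Y_{x,0}$ and put
\[
\OO:=\QQ[t,Y_x:x\in X]/(Y_x^2-Y_x+tY_{\varphi(x)}:x\in X),\qquad B:=R/t^mR.
\]
The ring $\OO$ is finite over $\QQ[t]$. It maps onto $B$, since the centers are
distinct. Let $B_j$ be the image of $V_j$ in $B$, with $B_{-1}=0$. The graded
space $\bigoplus_jB_j/(B_{j-1}+tB_{j-1})$ has dimension at most $\dim B=N$, and
the $Y_x$ act on it as in Lemma~\ref{cube}. Hence $B_{e+1}=B_e+tB_e$.

Let $\cF:=B_e\otimes_\QQ\QQ[t]$. By the degree of an element of $\cF$ we mean
its degree in $t$. The natural map $\cF\to B$ is surjective, and multiplication
by $Y_x$ lifts to a $\QQ[t]$-linear endomorphism $T_x$ of $\cF$ that raises
degrees by at most one. Let $\cR_0$ be the sum of the images of the operators
\[
T_xT_y-T_yT_x\qquad\text{and}\qquad T_x^2-T_x+tT_{\varphi(x)},
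\]
and put $\cR_{i+1}:=\cR_i+\sum_xT_x\cR_i$ and $\cR_{-1}:=0$. Each $\cR_i$ maps
to zero in $B$, and is generated over $\QQ[t]$ by elements of degree at most
$i+2$. Lemma~\ref{cube}, applied to
$\bigoplus_i(\cR_i/\cR_{i-1})\otimes\QQ(t)$, shows that $\cR_e$ and $\cR_{e+1}$
have the same span over $\QQ(t)$. Let $\cR$ be the intersection of this span
with $\cF$. Then $\cR$ is stable under the $T_x$. So $\cF/\cR$ is an
$\OO$-module, and it is free of rank at most $N$ over $\QQ[t]$.

Among the generating sets of $\cR_e$ consisting of nonzero elements of degree
at most $e+2$, choose one that minimizes $\sum(1+\deg)$. Its leading
coefficients are linearly independent in $B_e$. Their span therefore contains
the leading coefficient of every nonzero element of $\cR_e$, and hence of
$\cR$. It follows that every element of $\cR$ is congruent modulo $\cR_e$ to
one of degree at most $e+1$. So the image of $\cR$ in $B$ is an ideal contained
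in $B_{2e+1}$, and by hypothesis it is proper.

Consequently the support of $\cF/\cR$ contains the point of
$\operatorname{Spec}\OO$ given by $t=0$ and the center of some $\sigma$. Since
$\cF/\cR$ is free of rank at most $N$, its support is a union of irreducible
components of $\operatorname{Spec}\OO$, each of degree at most $N$ over the
$t$-line. By the Jacobian criterion, $\operatorname{Spec}\OO$ is \'etale over
the $t$-line at $t=0$. Thus only one component passes through our point, and
its function field is generated by $t$ and the $Y_0^{\sigma(x)}$.
\end{proof}

We combine this with Bousch's description of the generic Galois groups.

\begin{thm}[Bousch]\label{bousch}
Let $\gamma$ be transcendental over $\CC$, and fix $a\ge1$. Let $\Omega_p$ be
the set of points of $\overline{\CC(\gamma)}$ whose $a$th image under
$f_\gamma$ has exact period $p$. The Galois group of
$\CC(\gamma,\Omega_p)/\CC(\gamma)$ consists of all permutations of $\Omega_p$
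that commute with $f_\gamma$. As $p$ varies, these extensions are linearly
disjoint.
\end{thm}

See \cite[Ch.~3]{bousch}, and also \cite{gao} for the first assertion. The
second holds because the finite branch loci for different $p$ are disjoint and
the affine line is simply connected. Indeed, at a branch point for $p$, either
the critical point has eventual period $p$, or there is a parabolic cycle whose
length times the order of its multiplier is $p$.

\begin{cor}\label{algcor}
In the setting of Proposition~\ref{alg}, suppose that each $\sigma\in\Sigma$
assigns distinct words to distinct elements of $X$. If $\Sigma$ is not
$(2e+1,m)$-independent, then $\#X\le8\log_2(2N)$.
\end{cor}

\begin{proof}
Take $\sigma$ as in Proposition~\ref{alg}, and put $\gamma=1/(2t)-1/(4t^2)$.
The elements $(1/2-Y_0^{\sigma(x)})/t$ are distinct, and they form a set
$\tilde X$ with $f_\gamma(\tilde X)\subset\tilde X$. They generate an extension
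of $\CC(\gamma)$ of degree at most $2N$. We bound this degree from below by
using Theorem~\ref{bousch} to count restrictions of Galois automorphisms to
$\tilde X$.

Let $n_1$ be the number of periodic points in $\tilde X$, and $n_2$ the number
of nonperiodic points in $f_\gamma(\tilde X)$, so that $\#X\le2(n_1+n_2)$. The
number $\nu$ of $p$-cycles of $f_\gamma$ satisfies $p\nu\ge2^{p/2}$. If $j$ of
these cycles lie in $\tilde X$, then the number of restrictions to their union
is
\[
p^j\,\frac{\nu!}{(\nu-j)!}\ge(p\sqrt\nu)^j\ge2^{pj/4}.
\]
Each of the $n_2$ nonperiodic points contributes a further factor of $2$, from
the choice of images of its pre-images. Hence
$2N\ge2^{n_1/4+n_2}\ge2^{\#X/8}$.
\end{proof}

In the second criterion the number of branches does not appear. Call $\Sigma$
\textbf{$l$-full} if, for every $\sigma\in\Sigma$, every word of length $l$ is
an initial segment of some $\sigma(x)$.

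\begin{thm}[Independence of Jets]\label{jetthm}
For each positive integer $\Lambda$ there is a positive integer $C_1$ with the
following property. Suppose that $r\ge C_1$ and $E\ge C_1r$, and that $\Sigma$
is $(r,1)$-independent and $C_1r$-full. Then $\Sigma$ is
$(k,\Lambda k)$-independent for some $k$ with $r\le k\le C_1r$.
\end{thm}

The idea is that, if independence fails, the branches behave in low degree like
those of a curve of small genus. On such a curve the derivative of a function
has small height, and this is incompatible with the existence of a differential
polynomial that is very small on every branch. Differential polynomials are
used in this way in Diophantine approximation over function fields; see Osgood
\cite{osgood}. We first construct the one we need. For
$G\in\QQ[t,Y_0,Y_1,\dots][Z]$, write $G^\epsilon$ for the series obtained by
substituting $Y_j^\epsilon$ for $Y_j$ and $(Y_0^\epsilon)'$ for $Z$.

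\begin{lem}\label{osgood}
Let $A$ be a positive integer and put $J=4A^2$. There is an integer $C_0$ such
that, for each $\ell\ge C_0$, there is a polynomial $G=\sum_{b=0}^JG_bZ^b$ with
the following properties.
\begin{enumerate}[\textup(a\textup)]
\item Each $G_b$ lies in $\QQ[t,Y_0,\dots,Y_{\ell-1}]$ and has total degree at
most $2\ell$.
\item We have $\ord G^\epsilon\ge A\ell$ for every $\epsilon$.
\item We have $\ord G^\epsilon\le C_0\ell$ for every $\epsilon$ that begins
with a certain word of length $C_0\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Give $Y_j$ weight $2^j$ and $t$ weight $0$. The substitutions
$Y_j^2\mapsto Y_j-tY_{j+1}$ do not increase weight. Using them, fix a
$\QQ[t]$-linear rule that reduces each polynomial to a combination of
squarefree monomials in the $Y_j$. There are exactly $w$ such monomials of
weight less than $w$.

Differentiating \eqref{rec} gives $(1-2Y_j)Y_j'=Y_{j+1}+tY_{j+1}'$. Since
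$(1-2Y_j)^2=1-4tY_{j+1}$, every solution satisfies
\[
Y_0'=\sum_{j\ge0}t^jY_{j+1}\prod_{i=0}^j\frac{1-2Y_i}{1-4tY_{i+1}}.
\]
Let $p=\lceil\ell/2\rceil$, and let $\phi\in\ZZ[t,Y_0,\dots,Y_p]$ be the
truncation of the right side modulo $t^p$. It has weight at most $(p+2)2^p$.

Call $G$ \emph{admissible} if it has degree at most $J$ in $Z$, and each $G_b$
is multilinear in $Y_0,\dots,Y_{\ell-1}$ and of degree less than $\ell$ in $t$.
The admissible polynomials satisfy (a), and they form a space of dimension
$(J+1)\ell2^\ell$. Write $G=\sum_jG_j^*(Z-\phi)^j$. If $\ell$ is large in terms
of $J$, then each $G_j^*$ has weight less than $2^{\ell+1}$. Require the
reduction of $G_j^*$ to vanish modulo $t^{A\ell}$ for all $j<2A$. This imposes
at most $2A\cdot2^{\ell+1}\cdot A\ell=J\ell2^\ell$ linear conditions, so there
is a nonzero solution. It satisfies (b), because $\ord(Z-\phi)^\epsilon\ge\ell/2$.

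To prove (c), put $\mu(G):=\min_\epsilon\ord G^\epsilon$. We claim that every
nonzero admissible $G$ of degree $b$ in $Z$ satisfies
\begin{equation}\label{zero}
\mu(G)+2\ell+1\le3\cdot2^b\ell.
\end{equation}
If $b=0$ then $\mu(G)<\ell$, since a nonzero multilinear polynomial cannot
vanish on $\{0,1\}^\ell$. Let $b\ge1$. By induction, \eqref{zero} holds for
$G_Z=\partial G/\partial Z$. Choose $\epsilon$ with
$\ord G_Z^\epsilon=\mu(G_Z)$, and put $q=\mu(G_Z)+2\ell+1$. Let $\eta_1$ and
$\eta_2$ be words that first differ from $\epsilon$ at the indices $q$ and
$q+1$, respectively. The series $\xi_i:=Y_0^{\eta_i}-Y_0^\epsilon$ have orders
$q$ and $q+1$. By \eqref{diff} and Lemma~\ref{series}(b), for $j<\ell$ we have
\[
Y_j^{\eta_i}-Y_j^\epsilon\equiv
\xi_i\,t^{-j}\prod_{l<j}(1-2Y_l^\epsilon)\pmod{t^{2q-2\ell}}.
\]
These differences, and also $\xi_i'$, have order at least $q-\ell$. Taylor's
formula therefore gives
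\[
G^{\eta_i}-G^\epsilon\equiv\kappa\,\xi_i+G_Z^\epsilon\,\xi_i'
\pmod{t^{2q-2\ell}},
\]
where $\kappa\in\QQ((t))$ does not depend on $i$. Eliminating $\kappa$, we get
\[
(G^{\eta_2}-G^\epsilon)-\frac{\xi_2}{\xi_1}(G^{\eta_1}-G^\epsilon)
\equiv G_Z^\epsilon\,\xi_1\Bigl(\frac{\xi_2}{\xi_1}\Bigr)'
\pmod{t^{2q-2\ell}}.
\]
Since $\xi_2/\xi_1$ has order one, the right side has order exactly
$\mu(G_Z)+q$, which is less than $2q-2\ell$. Hence
$\mu(G)\le2\mu(G_Z)+2\ell+1$, and \eqref{zero} follows.

Finally, take $C_0\ge3\cdot2^J$ and choose $\epsilon$ with
$\ord G^\epsilon=\mu(G)$. If $\eta$ has the same first $C_0\ell$ letters as
$\epsilon$, then $G^\eta\equiv G^\epsilon\pmod{t^{C_0\ell-\ell}}$. As
$C_0\ell-\ell>\mu(G)$, this proves (c).
\end{proof}

We also need a linear form of Pl\"unnecke's inequality. Results of this kind
are due to Lecouvey \cite{lecouvey}, and the proof is that of Petridis
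\cite{petridis}.

\begin{lem}\label{plunnecke}
Let $U\ne0$ and $V\ni1$ be subspaces of a finite-dimensional commutative
$\QQ$-algebra, with $\dim UV\le\kappa\dim U$. Then some nonzero subspace
$U_0\subset U$ satisfies $\dim U_0V^\nu\le\kappa^\nu\dim U_0$ for all
$\nu\ge0$.
\end{lem}

\begin{proof}
Choose $U_0\ne0$ so that $\kappa_0:=\dim U_0V/\dim U_0$ is minimal. Since
$1\in V^\nu$, the space $V^\nu$ is spanned by units $g_1,g_2,\dots$. Let $Q_j$
be the span of $g_1,\dots,g_j$, and let
$Z_j=\{v\in U_0:g_jv\in Q_{j-1}U_0\}$. Then $g_jZ_jV\subset Q_{j-1}U_0V$, so
\begin{align*}
\dim Q_jU_0V-\dim Q_{j-1}U_0V&\le\dim U_0V-\dim Z_jV\\
&\le\kappa_0(\dim U_0-\dim Z_j)\\
&=\kappa_0(\dim Q_jU_0-\dim Q_{j-1}U_0).
\end{align*}
Summing over $j$ gives $\dim U_0V^{\nu+1}\le\kappa_0\dim U_0V^\nu$.
\end{proof}

The following proposition increases the ratio $m/k$ by a fixed factor.

\begin{prop}\label{step}
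Fix a positive integer $\Lambda$, and let $J$ and $C_0$ be as in
Lemma~\ref{osgood} for $A=25\Lambda$. Put
\[
i:=24J,\qquad a:=i+2C_0J+2,\qquad N:=2a-1.
\]
Suppose that $k\ge C_0$, that $k/2\le m\le\Lambda k$, that $E\ge Jk$, and that
$\Sigma$ is $C_0Jk$-full. If $\Sigma$ is $(k,m+1)$-independent, then it is
$(Nk,(N+1)m)$-independent.
\end{prop}

\begin{proof}
Put $W=V_k$, and choose $u\in W$ with $u\equiv t^m\pmod{t^{m+1}}$. Then
$uR=t^mR$ and $W+uR=R$. By induction,
\begin{equation}\label{onto}
W^b+u^bR=R\qquad(b\ge0).
\end{equation}
Suppose the conclusion is false. Then some nonzero linear functional $\omega$
on $R$ vanishes on $W^N+u^{N+1}R$. Let $B$ be the quotient of $R$ by the ideal
$\{F:\omega(FR)=0\}$. It is a nonzero algebra of the form
$\prod_\sigma\QQ[t]/(t^{m_\sigma})$, in which $u^{2a}=0$. We use the same
symbols for elements and subspaces of $R$ and for their images in $B$.

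\emph{Step 1: Dimensions.} For $0\le b\le N$ we have, in $B$,
\begin{equation}\label{gap}
F\in W^b\ \text{ and }\ u^{N-b}F=0\quad\Longrightarrow\quad F=0.
\end{equation}
Indeed, $\omega$ then vanishes on $FW^{N-b}+Fu^{N-b}R$, which is $FR$ by
\eqref{onto}. In particular,
\begin{equation}\label{gap2}
W^b\cap u^{b+1}B=0\qquad(0\le b\le N).
\end{equation}
Put $d=\dim B/uB>0$. Each quotient $u^bB/u^{b+1}B$ has dimension at most $d$.
By \eqref{gap}, multiplication by $u$ is injective on $W^b$ for $b<N$. Since
$W^{b+1}$ contains $uW^b$ and maps onto $B/uB$, we get $\dim W^b\ge bd$ for
$b\le N$.

Let $\bb=u^aB$ and $\bar B=B/\operatorname{Ann}(u^a)$. Multiplication by $u^a$
identifies $\bar B$ with $\bb$, and $\bar B$ is a quotient of $B/\bb$. By
\eqref{gap}, the space $W^i$ injects into $\bar B$. Call its image $U$, so that
$\dim U\ge id$.

The $\QQ$-dual $(B/\bb)^*$ is free of rank one over $B/\bb$, so we may choose a
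surjection of $B$-modules $\psi\colon(B/\bb)^*\to\bar B$. Define subspaces of
$\bar B$ by
\[
\cA:=\{\alpha:u^a\alpha\in W^{a+1}\},\qquad
\cB:=\{\psi(\beta):\beta\in(B/\bb)^*,\ \beta(W^{a-2})=0\}.
\]
Note that $\cA$ contains the image of $W$. We claim that
\begin{equation}\label{small}
\dim\cA U\le(i+2)d\qquad\text{and}\qquad\dim\cB U\le(i+2)d.
\end{equation}
For the first inequality, $u^a\cA U$ lies in $W^{a+i+1}\cap u^aB$, which
injects into $u^aB/u^{a+i+2}B$ by \eqref{gap2}. For the second, $\cB U$ lies in
the image under $\psi$ of the functionals that vanish on $W^{a-i-2}+u^aB$. By
\eqref{onto}, this subspace of $B$ has codimension at most
$\dim u^{a-i-2}B/u^aB$.

\emph{Step 2: Derivatives.} We show that there is a unit $\theta\in\bar B$ with
\begin{equation}\label{deriv}
\theta F'\in\cA\cB\qquad\text{for all }F\in V_k.
\end{equation}
The argument is modeled on Tate's construction of residues \cite{tate}. Define
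a linear map
\[
\Delta\colon\operatorname{Hom}_\QQ(B/\bb,\bb)=(B/\bb)^*\otimes_\QQ\bb
\longrightarrow\bar B,\qquad\beta\otimes u^a\alpha\longmapsto\psi(\beta)\alpha.
\]
It satisfies $\Delta(FT)=\Delta(TF)=F\Delta(T)$ for $F\in B$. If $\pi$ is a
$\QQ$-linear projection of $B$ onto $\bb$, then the commutator
$[\pi,F]=\pi F-F\pi$ vanishes on $\bb$ and takes values in $\bb$. So we may
define $\partial F:=\Delta([\pi,F])$. The difference of two projections lies in
$\operatorname{Hom}_\QQ(B/\bb,\bb)$, so $\partial$ does not depend on $\pi$.
The Leibniz rule for commutators shows that $\partial\colon B\to\bar B$ is a
derivation. Since $B$ is generated by idempotents and the nilpotent element
$t$, we have $\partial F=\theta F'$ for all $F\in R$, where
$\theta:=\partial t$.

To compute $\theta$, project along the span of $1,t,\dots,t^{am-1}$ in each
factor of $B$. The factors that survive in $\bar B$ are those with
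$m_\sigma>am$. On such a factor, $[\pi,t]=\beta\otimes t^{am}$, where $\beta$
extracts the coefficient of $t^{am-1}$. Here $\beta$ and $t^{am}$ generate the
corresponding factors of $(B/\bb)^*$ and $\bb$. Hence $\theta$ is a unit.

By \eqref{onto} and \eqref{gap2}, we may instead choose $\pi$ with
$W^{a-1}\subset\ker\pi\subset W^a$. Let $F\in W$. Then $[\pi,F]$ vanishes on
$W^{a-2}$. For $v\in\ker\pi$ we have $[\pi,F]v=\pi(Fv)\in W^{a+1}\cap\bb$, so
the whole image of $[\pi,F]$ lies in $W^{a+1}\cap\bb$. Therefore
$\partial F\in\cA\cB$, which is \eqref{deriv}.

\emph{Step 3: The contradiction.} Taking $F=t$ in \eqref{deriv} shows that
$\cB$ lies in none of the finitely many maximal ideals of $\bar B$. So $\cB$
contains a unit, and after multiplying $\psi$ by a unit we may assume that
$1\in\cB$. Put $\cV=\cA+\cB$. Both $\cA U$ and $\cB U$ contain $U$, so
\eqref{small} gives
\[
\dim\cV U\le2(i+2)d-\dim U\le(1+4/i)\dim U.
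\]
Since $(1+4/i)^{4J}\le\exp(2/3)<2$, Lemma~\ref{plunnecke} provides a nonzero
$U_0\subset U$ with
\begin{equation}\label{double}
\dim U_0\cV^{4J}<2\dim U_0.
\end{equation}

Let $G$ be given by Lemma~\ref{osgood} with $\ell=Jk$, and consider
\[
\tilde G:=\sum_{x\in X}c_x\bigl(G^{\sigma(x)}\bigr)_{\sigma\in\Sigma}\in R
\qquad(c_x\in\QQ).
\]
Every component of $\tilde G$ has order at least $25\Lambda Jk\ge(i+1)m$. By
fullness, if $(c_x)$ avoids finitely many proper subspaces, then every
component has order at most $C_0Jk\le2C_0Jm$. Thus
\[
\tilde G\in u^{i+1}R\qquad\text{and}\qquad u^{2C_0J}\in\tilde GR.
\]
The coefficients $G_b$ give elements of $V_{2\ell}=W^{2J}$. Moreover $\theta$
and $\theta Y_{x,0}'$ lie in $\cV^2$, by \eqref{deriv}. Hence $\theta^J$ and
$\theta^J\tilde G$ lie in $\cV^{4J}$. As $\theta$ is a unit, \eqref{double}
gives $\dim(U_0+\tilde GU_0)<2\dim U_0$.

So there are $F_1,F_2\in W^i\subset B$, not both zero, with
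$u^aF_1=u^a\tilde GF_2$. This element lies in $W^{a+i}\cap u^{a+i+1}B$, and so
it vanishes by \eqref{gap2}. Thus $u^aF_1=0$ and $u^{a+2C_0J}F_2=0$. Since
$a+2C_0J\le N-i$, it follows from \eqref{gap} that $F_1=F_2=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jetthm}]
The system is $(k,m+1)$-independent for $(k,m)=(2r,r)$. As long as
$m\le\Lambda k$, Proposition~\ref{step} lets us replace $(k,m)$ by
$(Nk,(N+1)m-1)$. This multiplies $m/k$ by at least $1+1/(2N)$. Hence
$m>\Lambda k$ after a number of steps bounded in terms of $\Lambda$. The ratio
$k/r$ remains bounded in terms of $\Lambda$, so the other hypotheses of the
proposition hold at every step if $C_1$ is large enough.
\end{proof}


\section{Arithmetic of Preperiodic Points}\label{arith}

From now on, implied constants depend only on $D$. For a place $v$ of a number
field, $|\cdot|_v$ extends a standard absolute value of $\QQ$, and $d_v$ is the
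local degree. The height of an affine point is the height of the corresponding
projective point. We first turn independence into a height inequality.

\begin{prop}\label{det}
Let $P=(t_0,(y_{x,j})_{x\in X,\,0\le j<E})$ be a point with $t_0\ne0$ whose
coordinates generate a number field $L$ of degree $d$. Let $\Sigma$ be
$(k,m)$-independent, with $m\ge2(k+d)$, and put $N=m\,\#\Sigma$. Let $T$ be a
set of finite places of $L$. Suppose that for each $v\in T$ we have
$|t_0|_v<1$, and some $\sigma\in\Sigma$ satisfies
\[
|y_{x,j}-Y_j^{\sigma(x)}(t_0)|_v\le|t_0|_v^m\qquad\text{for all }x,j.
\]
Then
\[
m\sum_{v\in T}d_v\log|t_0|_v^{-1}\le
(k+d)\,d\,h(P)+2mN+\frac{N+d}2\log(N+d).
\]
\end{prop}

\begin{proof}
To a polynomial of degree at most $k+d$ over $\overline\QQ$, attach its $N$
Taylor coefficients of order less than $m$ along the branches, and its values
at the $d$ conjugates of $P$. The resulting map to $\overline\QQ^{N+d}$ is
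surjective. Indeed, the conjugates are distinct, so polynomials of degree less
than $d$ take arbitrary values there. The minimal polynomial of $t_0$ vanishes
at all the conjugates and is a unit in $R$, so its multiples by polynomials of
degree at most $k$ supply arbitrary Taylor coefficients.

Choose $N+d$ monomials on which this map has a nonzero determinant $\Theta$.
Galois conjugation permutes the rows, so $\Theta^2\in\QQ$. The $N$ rows of
Taylor coefficients have integer entries. By Lemma~\ref{series}(a), these have
absolute value at most $6^m(4/3)^{m/2}\le\exp(2m)$. Let $\|P\|_v$ be the
maximum of $1$ and the $v$-adic absolute values of the coordinates. Hadamard's
inequality gives
\[
\log|\Theta|\le\frac{N+d}2\log(N+d)+2mN+(k+d)\sum_{v\mid\infty}d_v\log\|P\|_v.
\]
Now fix a prime $p$ and an embedding of $\overline\QQ$ in $\CC_p$. Each place
$v\mid p$ corresponds to $d_v$ rows of values, and their entries have absolute
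value at most $\|P\|_v^{k+d}$. If $v\in T$, we subtract from each such row the
values of the Taylor polynomials along $\sigma$. This is a row operation, and
it leaves entries of absolute value at most $|t_0|_v^m$. Hence
\[
\log|\Theta|_p\le(k+d)\sum_{v\mid p}d_v\log\|P\|_v
+m\sum_{v\mid p,\ v\in T}d_v\log|t_0|_v.
\]
The product formula for $\Theta^2$ completes the proof.
\end{proof}

Next we attach words to points of small height. Let $[K:\QQ]\le D$ and
$c\in K$, and let $\tau$ and $g$ be as in the introduction. Then
$h(c)=2h(\tau)+O(1)$. Moreover $\tau$ is integral wherever $c$ is, and the
converse holds at places of odd residue characteristic. Let $X$ be a set of
$n\ge2$ points of the form $\tau/2-x$ with $x\in K$. Let $L$ be a field with
$\QQ(\tau,X)\subset L\subset K(\tau)$, and put
\[
d:=[L:\QQ]\le2D,\qquad w_v:=d_v\log^+|\tau|_v,\qquad H:=\sum_vw_v=d\,h(\tau).
\]
The \textbf{weight} $w(T)$ of a set $T$ of places is $\sum_{v\in T}w_v$.

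Let $\lambda_v(z)=\lim2^{-j}\log^+|g^j(z)|_v$. The canonical height $\hat h$ of
$g$ satisfies $d\,\hat h(z)=\sum_vd_v\lambda_v(z)$ for $z\in L$, and
$\hat h(\tau/2-x)=\hat h_c(x)$; see \cite[Ch.~3]{ads}. Put $e_v=1$ if $v$ is
finite, and $e_v=2$ otherwise. If $|z|_v>e_v\max(1,|\tau|_v)$, then
$|g(z)|_v\ge|z|_v^2/e_v>|z|_v$, so $\lambda_v(z)\ge\log(|z|_v/e_v)$. Hence every
$z$ satisfies
\begin{equation}\label{local}
\log|z|_v\le\log e_v+\max(\log^+|\tau|_v,\lambda_v(z)).
\end{equation}

Put $I=\lceil\log_2n\rceil$, fix $M\ge I$, and assume that
\begin{equation}\label{hyp}
n\le H\qquad\text{and}\qquad
\sum_{z\in X}\sum_{j=0}^M\hat h(g^j(z))\le\frac{h(\tau)}n.
\end{equation}
Write $y_{z,j}=g^j(z)/\tau$. Let $S$ be the set of places $v$ of $L$ such that
$|\tau|_v>1$ (or $|\tau|_v\ge100$, if $v$ is archimedean) and
$|y_{z,j}|_v\le e_v$ for all $z\in X$ and $j\le M$. Let $v\in S$ and $j<M$. By
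\eqref{rec}, the number $y_{z,j}$ is close to exactly one of $0$ and $1$: the
distance is less than $1$ if $v$ is finite, and at most $1/25$ otherwise. These
letters form a word $\sigma_v(z)$ of length $M$, the \textbf{itinerary} of $z$
at $v$.

The next lemma recasts Benedetto's use of the product formula \cite{benedetto}
as a bound for a quadratic form.

\begin{lem}\label{energy}
Under the assumption \eqref{hyp}, the following hold.
\begin{enumerate}[\textup(a\textup)]
\item The places outside $S$ have total weight $O(H/n)$.
\item For each $v_0\in S$ we have
$\sum_{v\in S}w_v\Gamma(\sigma_{v_0},\sigma_v)^2=O(IH/n)$. In particular,
$w_{v_0}=O(IH/n)$.
\item Let $1\le l\le I$. The places $v\in S$ at which some word of length $l$
begins none of the $\sigma_v(z)$ have total weight $O(4^lIH/n)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $|\tau|_v>1$ and $|y_{z,j}|_v>e_v$, then $\lambda_v(g^j(z))>\log|\tau|_v$ by
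\eqref{local}. So \eqref{hyp} bounds the weight outside $S$ by $H/n+O(1)$,
which proves (a).

For a word $\epsilon$ of length $l$, let $\chi_{v,\epsilon}(z)$ be $1$ if
$\sigma_v(z)$ begins with $\epsilon$, and $0$ otherwise. Consider the positive
semidefinite form on $\RR^X$ given by
\[
Q(\alpha):=\sum_{v\in S}w_v\sum_{l=1}^I\ \sum_{\epsilon\in\{0,1\}^l}
\Bigl(\sum_{z\in X}\alpha_z\bigl(\chi_{v,\epsilon}(z)-2^{-l}\bigr)\Bigr)^2.
\]
Its matrix entry at $(z_1,z_2)$ is $\sum_{v\in S}w_v(l_v-1+2^{-I})$. Here $l_v$
is the largest $l\le I$ such that $\sigma_v(z_1)$ and $\sigma_v(z_2)$ have the
same first $l$ letters. The diagonal entries are at most $IH$.

Let $z_1\ne z_2$. For $v\in S$, equation \eqref{diff} gives
$d_v\log|z_1-z_2|_v\le(1-l_v)w_v$, with an additional term $O(I)$ if $v$ is
archimedean. For $v\notin S$ we use \eqref{local}. The product formula for
$z_1-z_2$ yields
\[
\sum_{v\in S}w_v(l_v-1)\le
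\sum_{v\notin S}w_v+d\,\hat h(z_1)+d\,\hat h(z_2)+O(I).
\]
By (a) and \eqref{hyp}, the off-diagonal entries are therefore bounded above by
$O(IH/n)$. Thus $Q(\alpha)=O(IH\sum\alpha_z^2)$ whenever all $\alpha_z\ge0$.
The same bound holds for every $\alpha$: if $\alpha_+$ and $\alpha_-$ are its
positive and negative parts, then $Q(\alpha)\le2Q(\alpha_+)+2Q(\alpha_-)$.

For (b), take $\alpha_z=(-1)^{\sigma_{v_0}(z)_0}$ and keep only the terms with
$l=1$. For (c), take $\alpha_z=1$. A missing word of length $l$ at $v$ then
contributes $w_vn^24^{-l}$ to $Q(\alpha)$.
\end{proof}

We prove the logarithmic bound first, since it shows the method in its simplest
form.

\begin{proof}[Proof of Theorem~\ref{logthm}]
Let $X=\{\tau/2-x:x\in\PrePer(f_c,K)\}$, which is finite by Northcott's
theorem, and let $L=\QQ(\tau,X)$. Fix a large integer $n_1=n_1(D)$. By
increasing $C$, we may assume that $\#X\ge n_1$ and $H\ge n_1$. Apply
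Lemma~\ref{energy}(a),(b) to a subset of $X$ with $n_1$ elements. If $n_1$ is
large enough, it shows that the archimedean places have total weight at most
$H/2$. So the set $T$ of finite places with $|\tau|_v>1$ has $w(T)\ge H/2$.

By \eqref{local}, each $z\in X$ has an infinite itinerary $\sigma_v(z)$ at each
$v\in T$. Lemma~\ref{series}(c) gives $z/\tau=Y_0^{\sigma_v(z)}(1/\tau)$ in
$L_v$. In particular, distinct points have distinct itineraries. Since
$g(X)\subset X$, the branch $\sigma_v$ is determined by the first letters of
its words. Hence $\Sigma:=\{\sigma_v:v\in T\}$ is a system with $E=1$. It has
at most $2Ds$ elements, and it is of the kind considered in
Corollary~\ref{algcor}, with $\varphi=g$.

Put $k=\lceil3\log_2s\rceil+k_0$ and $m=10k$, so that
$N=m\,\#\Sigma\le20Dks$. Choose $k_0=k_0(D)$ so large that $k\ge2D$ and
$k\ge2\log_2N+1$. By \eqref{local}, the point $P=(1/\tau,(z/\tau)_{z\in X})$
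satisfies $d\,h(P)\le H+d\log2\le2H$. If $\Sigma$ were $(k,m)$-independent,
Proposition~\ref{det} would give
\[
5kH\le4kH+O(ks\log s).
\]
Then $h(c)=O(s\log s)$, which is false if $C$ is large. So $\Sigma$ is not
$(k,m)$-independent, and Corollary~\ref{algcor} gives
$\#X\le8\log_2(2N)=O(\log s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C_1$ be the constant of Theorem~\ref{jetthm} for $\Lambda=50$, and put
\[
\delta:=\frac1{10^6C_1}.
\]
Call $z=\tau/2-x$ \emph{small} if $x$ belongs to the set in the theorem. We
first treat the case $s\ge s_1$, where $s_1=s_1(D)$ is sufficiently large and
$C\ge1$ is arbitrary. Suppose there is a set $X$ of
$n=\lfloor s^{1-\delta}\rfloor$ small points. We will derive a contradiction.

Take $L=\QQ(\tau,X)$ and $M=\lfloor\sqrt s/2\rfloor$. Let $s_L$ be the number
of finite places of $L$ with $|\tau|_v>1$, so that $s-1\le s_L\le2Ds$. Such a
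place above $p$ has $w_v\ge\log p$, and at most $2D$ places lie above any one
prime. Hence $H\ge\log(s_L!)-s_L\log(2D)$, so
\begin{equation}\label{primes}
H/s_L\ge\log s-O(1).
\end{equation}
In particular $n\le H$ and $\max(1,h(c))\le3h(\tau)$. The sum in \eqref{hyp} is
at most $3n2^{M+1-\sqrt s}h(\tau)$, so \eqref{hyp} holds.

\emph{Choice of places.} Let $S_1$ be the set of finite places $v\in S$ at
which every word of length $\lfloor I/4\rfloor$ begins some $\sigma_v(z)$. By
Lemma~\ref{energy}, we have $w(S_1)=(1-o(1))H$ as $s\to\infty$.

For $1\le i\le M/I$, partition $S_1$ according to the first $iI$ letters of all
the itineraries. Let $\Pi_i$ be this partition and $\Pi_i(v)$ the class of $v$.
By concavity of the logarithm, the entropy
\[
\Phi_i:=\sum_{v\in S_1}w_v\log_2\frac{w(S_1)}{w(\Pi_i(v))}
\]
lies between $0$ and $w(S_1)\log_2s_L$. Since $M/I$ is much larger than
$\log s$, there is an $i$ with $(i+1)I\le M$ and
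$\Phi_{i+1}-\Phi_i\le w(S_1)/100$. Within each class of $\Pi_i$, select one
class of $\Pi_{i+1}$ of greatest weight. A place $v$ outside the selected
classes has $w(\Pi_{i+1}(v))\le w(\Pi_i(v))/2$, so it contributes at least
$w_v$ to $\Phi_{i+1}-\Phi_i$. The other contributions are nonnegative. The
selected classes therefore have total weight at least $0.99\,w(S_1)$.

Discard the selected classes of weight less than $2H/(3s_L)$, and let $T$ be
the union of those that remain. There are at most $s_L$ classes, so
\begin{equation}\label{heavy}
w(T)\ge0.3H.
\end{equation}
Each remaining class defines a branch: take the first $(i+1)I$ letters of each
itinerary and continue with zeros. With $E=iI$ these branches have distinct
centers, so they form a system $\Sigma$. By \eqref{primes}, each remaining
class has weight at least $0.65\log s$, whence
\begin{equation}\label{few}
0.65\,\#\Sigma\,\log s\le w(T).
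\end{equation}

\emph{Independence.} By Lemma~\ref{energy}(b), every $\sigma\in\Sigma$
satisfies
\[
\sum_{\eta\in\Sigma}\Gamma(\sigma,\eta)^2
\le\frac{3s_L}{2H}\cdot O\Bigl(\frac{IH}n\Bigr)=O(s^\delta\log s).
\]
Proposition~\ref{gram} shows that $\Sigma$ is $(r,1)$-independent for
$r=23\lceil2\delta\log_2s\rceil$. For large $s$ we have $r\ge C_1$ and
\[
C_1r\le5\cdot10^{-5}\log_2s\le\lfloor I/4\rfloor\le E.
\]
In particular $\Sigma$ is $C_1r$-full. By Theorem~\ref{jetthm}, it is
$(k,m)$-independent with $r\le k\le C_1r$ and $m=50k$. Note that
$2(k+d)\le m\le0.004\log s\le I$.

\emph{The height inequality.} Let $P=(1/\tau,(y_{z,j})_{z\in X,\,j<E})$. Its
coordinates generate $L$. The corresponding projective point has coordinates
$\tau$, $1$ and the $g^j(z)$, so \eqref{local} and \eqref{hyp} give
\[
d\,h(P)\le H+H/n+d\log2\le2H.
\]
Let $v\in T$, and let $\sigma$ be the branch of its class.
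Lemma~\ref{series}(c), with $l=(i+1)I$, gives
\[
|y_{z,j}-Y_j^{\sigma(z)}(1/\tau)|_v\le|\tau|_v^{-I}\le|\tau|_v^{-m}
\qquad(j<E).
\]
So Proposition~\ref{det} applies. The number $N=m\,\#\Sigma$ tends to infinity
with $s$ and is $O(s\log s)$. For large $s$, inequality \eqref{few} therefore
gives
\[
2mN+\frac{N+d}2\log(N+d)\le0.52\,N\log s\le0.8\,m\,w(T).
\]
We conclude that $0.2\,m\,w(T)\le2(k+d)H$. By \eqref{heavy}, the left side is
at least $3kH$. Thus $k\le2d\le4D$, which is impossible for large $s$ because
$k\ge r$.

It remains to treat $s<s_1$. Fix a large integer $n=n(D)$ and take $M=I$.
Suppose that $h(\tau)\ge n$ and that there are $n$ small points. If $C$ is
large in terms of $n$, these points satisfy \eqref{hyp}. Since
$\#S\le2D(s_1+1)$, Lemma~\ref{energy}(a),(b) gives $H=O(s_1IH/n)$. This is
false for large $n$. If instead $h(\tau)<n$, then $h(c)=O(1)$. Since
\begin{equation}\label{compare}
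|\hat h_c(x)-h(x)|\le h(c)+\log2,
\end{equation}
the set in the theorem then consists of numbers of bounded height and degree.
By Northcott's theorem it has $O(1)$ elements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lang}]
Let $C$ be as in Theorem~\ref{main}. In (a), the points $f_c^j(x)$ with
$0\le j\le Cs^{1-\delta}$ are distinct, so one of them lies outside the set in
that theorem. The claim follows, with a larger constant, from
$\hat h_c(f_c^j(x))=2^j\hat h_c(x)$ and $\sqrt s\le s^{1-\delta}$.

In (b), the points $f_c^j(x)$ with $0\le j\le N$ are distinct, by minimality of
$N$. By \eqref{compare},
\[
\hat h_c(f_c^j(x))=2^{j-N}\hat h_c(a)\le2^{j-N+1}(1+h(a))\max(1,h(c)).
\]
So all but $\sqrt s+\log_2(1+h(a))+O(1)$ of these points are counted in
Theorem~\ref{main}.
\end{proof}

\begin{remark}
No argument that applies uniformly to all global fields can give a bound
smaller than the number of bad places. Over $\FF_2(\tau)$, the map
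$g(z)=z^2+\tau z$ defines the Carlitz module. The torsion for an irreducible
polynomial of degree $e$ consists of $2^e$ preperiodic points, and it generates
a field in which $\tau$ has at most $2^e-1$ poles. Our proof uses
characteristic zero in Proposition~\ref{gram} and Lemma~\ref{osgood}, and it
uses the bound on $[K:\QQ]$ in \eqref{primes}.
\end{remark}

\begin{remark}
Theorem~\ref{main} rests on the gap between the coefficient $1$ of $\log s$ in
\eqref{primes} and the coefficient $1/2$ that comes from Hadamard's inequality.
In the proof of Theorem~\ref{logthm} this gap is used up by the term $2mN$,
because there $m$ is a large multiple of $\log s$. We do not know how to prove
the bound $O(\log s)$ for the remaining parameters, those with
$h(c)<Cs\log s$.
\end{remark}


\end{document}
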